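\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sE}{\mathcal E}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sU}{\mathcal U}
\newcommand{\sW}{\mathcal W}
\newcommand{\hh}{\hat h_f}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gonal}{gonal}
\DeclareMathOperator{\Preper}{Preper}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
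\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[The Morton--Silverman Conjecture in positive characteristic]{Gonality of Small Curves and the Morton--Silverman Conjecture in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Morton--Silverman Uniform Boundedness Conjecture for rational maps of $\P^1$ over global function fields, and more generally over all finitely generated fields of positive characteristic. There is no hypothesis on the characteristic, on separability, or on reduction.

This follows from a theorem over function fields of curves with arbitrary constant field. A non-isotrivial rational map of degree $d$ has at most $C(d,D)$ preperiodic points of gonality at most $D$, and every other point of gonality at most $D$ has canonical height at least $c(d,D)$ times the height of the map. In particular the Gonality Conjecture and the dynamical Lang conjecture hold in every characteristic, with constants independent of the characteristic.

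The proof combines non-archimedean potential theory, Siu's inequality, and Hasse derivatives of all orders.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Uniform Boundedness Conjecture}
Let $K$ be a field and let $f\in K(z)$ be a rational map of degree $d\geq2$. We write $\Preper(f,K)$ for the set of points of $\P^1(K)$ with finite forward orbit. For a number field $K$, Morton and Silverman \cite{MS} conjectured that the size of this set is bounded in terms of $d$ and $[K:\Q]$. Over the remaining global fields the conjecture reads as follows.

\begin{con}[Uniform Boundedness over global function fields]\label{con:MS}
Let $K$ be an extension of $\F_q(t)$ of degree at most $D$, and let $f\in K(z)$ have degree $d\geq2$. Then $\#\Preper(f,K)$ is bounded in terms of $d$, $D$ and $q$.
\end{con}

Our first theorem proves this conjecture in a stronger form.

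\begin{thm}\label{thm:MS}
For all $d\geq2$ and $D\geq1$ there is a constant $C=C(d,D)$ with the following property. Let $K$ be a finitely generated field of positive characteristic, with field of constants $\F_q$. Assume that $K$ has degree at most $D$ over a purely transcendental extension of $\F_q$. Then every $f\in K(z)$ of degree $d$ satisfies
$$\#\Preper(f,K)\leq\max\{C,\,q+1\}.$$
\end{thm}

The term $q+1$ is attained by every $f\in\F_q(z)$. The constant $C$ does not depend on the characteristic, and $f$ may be inseparable or wildly ramified.

\subsection{Gonality of small curves}
Let $k$ be an algebraically closed field of any characteristic, let $B$ be a smooth projective curve over $k$, and let $K=k(B)$. The \emph{gonality} $\gonal(K)$ is the least degree of a non-constant map $B\to\P^1$. A map $f\in K(z)$ is a one-parameter family of rational maps. It is \emph{isotrivial} if it is conjugate over $\overline K$ to a map defined over $k$. A point $x\in\P^1(\overline K)$ is a horizontal curve in $B\times\P^1$ with function field $K(x)$, called a \emph{dynatomic curve} when $x$ is preperiodic. Put
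$$\Preper(f,D):=\{x\in\P^1(\overline K): x\text{ is preperiodic and }\gonal(K(x))\leq D\}.$$

Let $\hgt$ be the Weil height on projective spaces over $\overline K$, normalized so that the height of $x\in K$ is the degree of $x:B\to\P^1$. Let $\hgt(f)$ be the height of the vector of coefficients of $f$, and let $\hh(x)=\lim d^{-n}\hgt(f^n(x))$ be the canonical height. Finally let
$$h(f):=\inf\{\hgt(\varphi\circ f\circ\varphi^{-1}):\varphi\in\PGL_2(\overline K)\}.$$
This is at least a positive multiple of the height of the point defined by $f$ in the affine moduli space $\mathcal M_d$ of \cite{Si98}. So $h(f)>0$ exactly when $f$ is non-isotrivial.

\begin{thm}[Small curves of bounded gonality]\label{thm:main}
For all $d\geq2$ and $D\geq1$ there are constants $C=C(d,D)$ and $c=c(d,D)>0$ with the following property. Let $k$ be any algebraically closed field, let $K=k(B)$, and let $f\in K(z)$ be non-isotrivial of degree $d$. Then the set
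$$\{x\in\P^1(\overline K):\gonal(K(x))\leq D,\ \hh(x)\leq c\,h(f)\}$$
equals $\Preper(f,D)$ and has at most $C$ elements.
\end{thm}

Theorem \ref{thm:main} contains the Geometric Uniform Boundedness Conjecture for $\P^1$ \cite[Conjecture 1.12]{JX} and the function field form of the dynamical Lang conjecture \cite[Conjecture 4.98]{Si07}, both in every characteristic. It also has the following consequences.

\begin{cor}[Gonality Conjecture]\label{cor:gon}
For each $d\geq 2$ there is a function $\gamma_d(n)$ tending to infinity such that, for every non-isotrivial family of degree $d$ in any characteristic, a dynatomic curve whose generic point has an orbit of $n$ elements has gonality at least $\gamma_d(n)$.
\end{cor}

\begin{cor}[Iterated preimages]\label{cor:preim}
In the setting of Theorem \ref{thm:main}, let $a\in\P^1(\overline K)$. The number of iterated preimages $x$ of $a$ with $\gonal(K(x))\leq D$ is at most $C+2\hh(a)/(c\,h(f))$.
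\end{cor}

\begin{rem}
The proof uses ultraproducts, and we do not make $C$ and $c$ explicit. We prove nothing over number fields, and we do not treat $\P^N$ for $N\geq2$. In positive characteristic the higher-dimensional problem has a new feature: the non-isotrivial abelian surfaces of Moret-Bailly \cite{MB} have Zariski dense $k(t)$-rational torsion.
\end{rem}

\subsection{Previous results}

\subsubsection{Results in positive characteristic.}
To our knowledge, Conjecture \ref{con:MS} has appeared in the literature only for special families.
\begin{itemize}
\item[(i)] Doyle--Poonen \cite{DP} proved gonality growth and uniform boundedness for $z^d+c$ when the characteristic does not divide $d$. Doyle--Faber \cite{DF} added further one-parameter families.
\item[(ii)] Torsion on elliptic curves, which corresponds to Latt\`es maps, was bounded by Cojocaru--Hall \cite{CH} in terms of the genus and by Poonen \cite{Po07} in terms of the gonality. Gao--Gu \cite{GG} give an explicit Lang-type height bound for elliptic curves. Their constant involves the inseparable degree of the $j$-invariant, while Theorem \ref{thm:main} has no such factor.
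\item[(iii)] Poonen \cite{Po97} bounded the torsion of Drinfeld modules of rank one, which is a case of Conjecture \ref{con:MS} for additive polynomials.
\item[(iv)] For a single non-isotrivial map, Baker \cite{Ba} proved that the $K$-points of sufficiently small height are finite in number. Benedetto \cite{Be} and Canci--Paladino \cite{CP} gave bounds that depend on the number of places of bad reduction.
\end{itemize}

\subsubsection{Results in characteristic zero.}
Our starting point is the work of Ji--Xie \cite{JX}. Over $\C$ they proved that gonality tends to infinity along the dynatomic curves of any non-isotrivial one-parameter family, and they deduced uniform boundedness along each curve in $\mathcal M_d$. Their bound depends on that curve, and their method rests on bifurcation currents. Looper \cite{Lo1,Lo2} treated polynomials under the $abcd$ conjecture, and R.~Zhang \cite{RZ} treated unicritical polynomials of degree at least $4$ over number fields. For abelian varieties over function fields, uniform boundedness and the Lang--Silverman conjecture are due to Looper--Yap \cite{LY}, with explicit bounds in \cite{GG}. Both proofs use the Arakelov inequality, which fails in characteristic $p$ because Frobenius pullback increases heights without changing the bad places.

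\subsection{Strategy of the proof}
Suppose that Theorem \ref{thm:main} fails. In an ultraproduct of counterexamples we obtain a map $f$ of height $h$ and an infinite orbit of points $x_n$ of canonical height $o(h)$. We normalize $f$ so that $0,1,\infty$ are preperiodic. A Weil restriction replaces $x_n$ by a point $y_n$ over a rational function field $k(t)$.

The Hasse derivatives $\partial_j$ preserve every local ring of the $t$-line. So the $j$-th derivative of $y_n$ is an integral section of an affine bundle under the tangent space. Potential theory lets us choose the integral structure so that this tangent space has slopes at most $-ch$. Siu's inequality then forces $\partial_jy_n$ to be given by a single purely inseparable function of $y_n$, for every $j$.

Invariance under $f$ shows that these functions have no poles. We can therefore evaluate them at preperiodic points, and this shows that $f$ and $x_n$ have derivative zero. One derivative is not enough here, because an inseparable map is semi-conjugate to its own Frobenius twist.

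So $f$ and the orbit descend to $K^p$. If this descent never stops, the genus and the number of bad places are $o(h)$, and the Riemann--Hurwitz formula gives a contradiction.

Several ingredients have a history. Bounding curves through their derivatives goes back to Bogomolov \cite{Bo}, and jets in characteristic $p$ were used by Buium--Voloch \cite{BV} and Hrushovski \cite{Hr}. Deducing equidistribution from Siu's inequality is Yuan's method \cite{Yu}, and Proposition \ref{prop:height}(2) is a relative form of Zhang's inequality \cite{Zh}. Combining equidistribution with an $abc$-type inequality is the idea of Looper \cite{Lo1}. Ultrafilters and Weil restriction are used for uniformity in \cite{LY}, and our limit heights are of the kind studied in \cite{GVF}.

\subsection{Organization of the paper}
Section \ref{sec:local} contains three estimates for a single map. Section \ref{sec:inter} develops intersection theory for sequences of families. In Section \ref{sec:hasse} we prove that small orbits have derivative zero. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and its consequences in Section \ref{sec:ubc}.

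\section{Local heights on the projective line}\label{sec:local}

In this section $K=k(B)$, the map $f\in K(z)$ has degree $d\geq2$, and $h:=\hgt(f)\geq1$. For a place $w$ of $K$ we put $|\cdot|_w=e^{-\ord_w}$, and $\C_w$ denotes a completed algebraic closure of $K_w$.

\subsection{Green functions}
For $x,y\in\P^1(\C_w)$ with lifts $X,Y\in\C_w^2$ put
$$\lambda_w(x,y):=-\log\frac{|X\wedge Y|_w}{\|X\|_w\|Y\|_w}\geq0.$$
Choose a homogeneous lift $(P,Q)$ of $f$ whose largest coefficient has absolute value $1$ at $w$, and put $r_w:=\ord_w\Res(P,Q)$. We call $w$ \emph{good} if $r_w=0$ and \emph{bad} otherwise. By the product formula $\sum_wr_w=2dh$. The function
$$\eta_w(x):=\log\|(P,Q)(X)\|_w-d\log\|X\|_w$$
takes values in $[-r_w,0]$. Define
$$u_w:=\sum_{n\geq0}d^{-n-1}\eta_w\circ f^n,\qquad G_w(x,y):=\lambda_w(x,y)+u_w(x)+u_w(y)+\frac{r_w}{d(d-1)}.$$
For $x\in\P^1(K)$ we have $\hh(x)=\hgt(x)+\sum_wu_w(x)+h/(d-1)$. Hence, for distinct $x,y\in\P^1(K)$,
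\begin{equation}\label{eq:global}
|\hh(x)-\hgt(x)|\leq3h,\qquad\sum_wG_w(x,y)=\hh(x)+\hh(y).
\end{equation}
The ultrametric inequality gives $\lambda_w(f(x),f(y))\geq\lambda_w(x,y)-2r_w$, and $\eta_w(x)=\eta_w(y)$ when $\lambda_w(x,y)>r_w$. Comparing the first $m$ terms of the series, we get
\begin{equation}\label{eq:holder}
|u_w(x)-u_w(y)|\leq d^{-m}r_w\qquad\text{if }\lambda_w(x,y)\geq2mr_w.
\end{equation}

The function $G_w$ extends to the Berkovich line as the normalized Arakelov--Green function of $f$. We use the \emph{energy inequality}: $\iint G_w\,d\mu\,d\mu\geq0$ for every probability measure $\mu$ on the Berkovich line. It holds in every characteristic \cite[Theorem 8.53 and \S10.2]{BR}; see also \cite{FRL}.

\subsection{Heights and distances of small points}
Put $c_0:=1/((d+1)(2d+1))$.

\begin{lem}\label{lem:interp}
At most $2d$ points $x\in\P^1(K)$ satisfy $\max\{\hgt(x),\hgt(f(x))\}<c_0h$.
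\end{lem}

\begin{proof}
The value of $f$ at such a point imposes a linear equation of height less than $(d+1)c_0h$ on the coefficients of $(P,Q)$. Suppose there are $2d+1$ such points. If $(P_1,Q_1)$ solves the corresponding equations, then the form $PQ_1-P_1Q$ of degree $2d$ vanishes, so $(P_1,Q_1)$ is proportional to $(P,Q)$. Cramer's rule now gives $h<(2d+1)(d+1)c_0h=h$.
\end{proof}

For an integer $m\geq2$ and distinct $x,a\in\P^1(K)$, define
$$e_m(x,a):=\sum_w\max\{\lambda_w(x,a)-2mr_w,\,0\},\qquad\varepsilon_m:=9d(m+1)d^{-m/2}.$$
Note that $\varepsilon_m\to0$, and that $e_m(x,a)$ counts all collisions of $x$ with $a$ at good places.

\begin{lem}\label{lem:excess}
Let $a\in\P^1(K)$ be preperiodic. Fewer than $d^m$ points $x\in\P^1(K)\setminus\{a\}$ satisfy both $\hh(x)\leq d^{-m}h$ and $e_m(x,a)>\varepsilon_mh$.
\end{lem}

\begin{proof}
Suppose that $z_1,\dots,z_{d^m}$ are such points, and put $z_0=a$ and $\vartheta=d^{-m/2}\leq1/2$. Give $z_0$ the weight $b_0=\vartheta$ and each other point the weight $b_i=(1-\vartheta)d^{-m}$. Then $\sum b_i=1$ and $\sum b_i^2\leq2\vartheta^2$.

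Fix $w$, and let $\zeta_i$ be the Berkovich point of the disc $\{\lambda_w(\cdot,z_i)\geq2mr_w\}$; for good $w$ this is the Gauss point. Then $\lambda_w(\zeta_i,\zeta_j)=\min\{\lambda_w(z_i,z_j),2mr_w\}$. So $G_w(\zeta_i,\zeta_i)\leq(2m+1)r_w$, and \eqref{eq:holder} gives, for $i\neq j$,
$$G_w(\zeta_i,\zeta_j)\leq G_w(z_i,z_j)-\max\{\lambda_w(z_i,z_j)-2mr_w,0\}+2\vartheta^2r_w.$$
Apply the energy inequality to $\sum b_i\delta_{\zeta_i}$ and sum over $w$. By \eqref{eq:global},
$$\sum_{i\neq j}b_ib_j\,e_m(z_i,z_j)\leq2\vartheta^2h+2dh\,(4m+4)\vartheta^2\leq\vartheta\varepsilon_mh.$$
The terms with $i=0$ or $j=0$ add up to more than $2\vartheta(1-\vartheta)\varepsilon_mh\geq\vartheta\varepsilon_mh$. This is a contradiction.
\end{proof}

\subsection{A negative lattice in the tangent space}
Let $t\in K$ be such that $K/k(t)$ is separable of degree $D$. Let $\Tr$ be the trace of this extension and $g$ the genus of $B$. We denote places of $k(t)$ by $v$.

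\begin{lem}\label{lem:lattice}
Let $m\geq2$ and $\nu\geq1$ be integers. There are a constant $C_1=C_1(d,D,m,\nu)$ and a set $\Psi\subset K\times\PGL_2(K)$ of at most $C_1$ pairs $(\beta,\varphi)$, of height at most $C_1(h+g)$, with the following property.

Let $x\in K\setminus\{0,1\}$ be a pole of none of the $\varphi$. Then the linear forms $u\mapsto\Tr(\beta\varphi'(x)u)$ on $K$ have no common zero $u\neq 0$. Moreover, let $u\in K^\times$ and let $\mathfrak a=\sum a_v[v]$ be a divisor on the $t$-line such that
$$\ord_v\Tr(\beta\varphi'(x)u)\geq a_v\quad\text{whenever }(\beta,\varphi)\in\Psi\text{ and }\ord_v\Tr(\beta\varphi(x))\geq0.$$
Then
$$D\deg\mathfrak a\leq-\hgt(x)+\frac{2dh}{\nu}+\sum_{a\in\{0,1,\infty\}}e_m(x,a).$$
\end{lem}

\begin{proof}
Put $b_0=1$. For $1\leq j\leq2m\nu$ choose $b_j\in K^\times$ with $\ord_wb_j=\lfloor jr_w/\nu\rfloor$ at every bad place $w$. Since divisors of degree $2g$ are base point free, we can take $\hgt(b_j)\leq4mdh+2g$. Let $\Phi$ be the set of M\"obius maps
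$$z/b_j,\qquad(z-1)/b_j,\qquad1/(zb_j)\qquad(0\leq j\leq2m\nu).$$

For each $w$ we choose $\varphi_w\in\Phi$ with $|\varphi_w(x)|_w\leq1$. At most one of the numbers $\lambda_w(x,a)$, $a\in\{0,1,\infty\}$, is positive. If none is, take $\varphi_w=z$. If $\lambda:=\lambda_w(x,a)>0$, use the first, second or third kind of map according as $a=0,1,\infty$. Take $j=0$ if $w$ is good, and otherwise the largest $j$ with $\lfloor jr_w/\nu\rfloor\leq\lambda$. Since $\lambda$ is an integer,
$$0\leq\lambda-\ord_wb_j\leq r_w/\nu+\max\{\lambda-2mr_w,0\}.$$
Now $\log|\varphi_w'(x)|_w$ equals $\ord_wb_j$ in the first two cases and $\ord_wb_j-2\lambda$ in the third. As $\sum_w\lambda_w(x,a)=\hgt(x)$ for each $a$, we obtain
\begin{equation}\label{eq:positive}
\sum_w\log|\varphi_w'(x)|_w\geq\hgt(x)-\frac{2dh}{\nu}-\sum_{a\in\{0,1,\infty\}}e_m(x,a).
\end{equation}

Let $\mathfrak d$ be the different divisor of $t:B\to\P^1$, of degree $2g-2+2D$. The trace identifies $t_*\sO_B(\mathfrak d)$ with the dual of $t_*\sO_B$, which is a sum of $D$ line bundles of degree $\leq0$. So $t_*\sO_B(\mathfrak d)$ is generated by at most $2D$ global sections $\beta\in K$, each of height at most $\deg\mathfrak d$. Fix $D+1$ distinct constants $\kappa\in k$. Let $\Psi$ consist of all pairs $(\beta,1/(\varphi_0-\kappa))$ with $\varphi_0\in\Phi$. The first assertion holds because the $\beta$ span $K$ over $k(t)$.

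Let $w$ lie over $v$. One of the constants $\kappa$ differs from the value of $\varphi_w(x)$ at every place over $v$. For this $\kappa$ and $\varphi=1/(\varphi_w-\kappa)$, the element $\varphi(x)$ is integral at every place over $v$, and $|\varphi'(x)|_w=|\varphi_w'(x)|_w$. So $\Tr(\beta\varphi(x))$ is integral at $v$ for every $\beta$. By the hypothesis and trace duality, $\ord_w(\varphi'(x)u)\geq e(w/v)\,a_v$. Summing over $w$ gives
$$D\deg\mathfrak a\leq-\sum_w\log|\varphi'_w(x)|_w,$$
and we conclude by \eqref{eq:positive}.
\end{proof}

\section{Intersection theory for sequences of families}\label{sec:inter}

\subsection{Ultraproducts and models}\label{ss:models}
Fix a non-principal ultrafilter $\sU$ on the positive integers, algebraically closed fields $k_i$, and integers $h_i\geq1$. ``Almost all $i$'', $O(h)$ and $o(h)$ refer to $\sU$. In this section and the next, $k:=\prod_\sU k_i$. Let $F^*:=\prod_\sU k_i(t)$, and let $F\subset F^*$ be the subfield of elements of height $O(h)$.

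Varieties are geometrically integral. A finite collection of varieties, morphisms and bundles over $k$ (resp. $F$) is defined over a finitely generated ring. It therefore specializes to $k_i$ (resp. $k_i(t)$) for almost all $i$, and properties such as dimension, geometric integrality, flatness and ampleness are preserved. We denote specializations by the index $i$.

Let $V$ be a quasi-projective variety over $F$. A set $S\subset V(F)$ is \emph{bounded} if there is a constant $C$ such that each $y\in S$ satisfies $\hgt(y_i)\leq Ch_i$ for almost all $i$. A \emph{generic family} on $V$ is an ultrafilter $\omega$ on a bounded set, none of whose members lies in a proper closed subset of $V$. Every bounded Zariski dense set carries a generic family. The closure of a set of $F$-points is defined over $F$, so $\omega$-almost all $y$ also avoid any given proper closed subset of $V_{F^*}$. ``Almost all $(y,i)$'' means: for $\omega$-almost all $y$, for almost all $i$.

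A \emph{model} of $V$ is a projective $k$-variety $Y$ with an embedding $k(Y)\subset F(V)$, such that $t$ is a morphism $Y\to\P^1$ and $k(Y)$ generates $F(V)$ over $F$. Any finite subset of $F(V)$ lies in the function field of a model, and any two models are dominated by a third. We pull back bundles to higher models without comment.

Viewed over $k_i$, the variety $V_i$ maps birationally onto a subvariety $\widetilde V_i\subset Y_i$ of dimension $n:=\dim V+1$. A point $y\in V(F)$ outside a proper closed subset gives curves $\gamma_{y,i}:\P^1\to\widetilde V_i$, which are sections of $t$. For $\Q$-line bundles on $Y$ we put
$$\langle A_1\cdots A_n\rangle:=\lim_{\sU}\frac{(A_1\cdots A_n\cdot\widetilde V_i)}{h_i},\qquad[A]_\omega:=\lim_{\omega}\lim_{\sU}\frac{\deg\gamma_{y,i}^*A}{h_i}.$$
These numbers do not change on passing to a higher model. The second is finite because the family is bounded. The finiteness of the first is shown in the next proof.

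\subsection{A uniform form of Siu's inequality}

\begin{lem}\label{lem:siu}
Let $A,A'$ be nef $\Q$-line bundles on a model of $V$, with $\langle A^n\rangle>n\langle A^{n-1}A'\rangle$. Then $[A]_\omega\geq[A']_\omega$ for every generic family $\omega$ on $V$.
\end{lem}

\begin{proof}
We follow the usual proof of Siu's inequality \cite[Theorem 2.2.15]{La}, keeping track of the error terms. By flattening, we may assume that the model is a flat family $\pi:Y\to M$. Here $M$ is a projective $k$-variety with $k(M)\subset F$ on which $t$ is a morphism, and the generic fiber of $\pi$ becomes birational to $V$ over $F$. The inclusion $k(M)\subset F$ gives sections $\iota_i:\P^1\to M_i$ of $t$, on which any fixed bundle has degree $O(h)$. By flatness, $\widetilde V_i$ is the pullback of $Y_i$ under $\iota_i$.

Let $A$ be very ample on $Y$. For $l\geq l_0$ the sheaf $\pi_*\sO(lA)$ is locally free and commutes with base change, and the higher direct images vanish. Therefore
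$$h^0(\widetilde V_i,lA)\geq\chi(\widetilde V_i,lA)=\deg\iota_i^*\pi_*\sO(lA)+\operatorname{rank}\pi_*\sO(lA).$$
The polynomial $\chi(\widetilde V_i,lA)$ has degree at most $n$, and its values at $l_0,\dots,l_0+n$ are $O(h)$. So all its coefficients are $O(h)$. In particular $\langle A^n\rangle$ is finite, and by multilinearity so are all the products $\langle A_1\cdots A_n\rangle$.

After a small ample perturbation and scaling, we may assume that $A$ and $A'$ are very ample. Let $\Delta$ be a general member of $|A'|$ on $\widetilde V_i$. General hyperplane sections of reduced projective schemes are reduced in every characteristic. Cutting repeatedly by members of $|A|$ therefore gives
$$h^0(\Delta,lA)\leq(A^{n-1}A'\cdot\widetilde V_i)\binom{l+n-1}{n-1}.$$
Hence there is a constant $C$, independent of $l\geq l_0$, such that for almost all $i$
\begin{align*}
h^0(\widetilde V_i,lA-lA')&\geq h^0(\widetilde V_i,lA)-l\,h^0(\Delta,lA)\\
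&\geq\frac{l^n}{n!}\big((A^n-nA^{n-1}A')\cdot\widetilde V_i\big)-Cl^{n-1}h_i.
\end{align*}
Fix $l$ so large that this is positive for almost all $i$, and choose nonzero sections $s_i$. On the generic fiber over the $t$-line, the zeros of $s_i$ lie in a hypersurface of degree $l$ for the embedding given by $A$. These hypersurfaces define a proper closed subset of $V_{F^*}$. So $\gamma_{y,i}^*s_i\neq0$, and thus $\deg\gamma_{y,i}^*(A-A')\geq0$, for almost all $(y,i)$.
\end{proof}

\subsection{Small families}
Let $X\subset\P^r$ be a projective variety over $F$, and let $\tilde f:X\to X$ be an endomorphism given by forms of degree $d\geq2$ with no common zero on $X$. Let $V\to X$ be a morphism which is generically finite onto its image, with $N:=\dim V\geq1$. A bounded set $S\subset V(F)$ is \emph{small} if the union of the forward orbits of its image in $X$ is also bounded. A generic family on a small set is called small.

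Let $\sE$ be a vector bundle on a model $Y$ of $V$, let $\P(\sE)$ be its bundle of lines, and let $\xi=\sO(1)$. Over a dense open subset of $V$ this gives a projective bundle. Let $W$ be a subvariety of that bundle which dominates $V$, with generic fiber of dimension $e$ and degree $\delta$. After enlarging $Y$, the variety $W$ has a model $\sW\subset\P(\sE)$ which is flat over $Y$. Let $\sN_W$ be the line bundle on $Y$ given by the Deligne pairing of $e+1$ copies of $\xi$ along $\sW$. Concretely, it is the $(e+1)$-st finite difference in $l$ of the determinant of the direct image of $\sO_\sW(l\xi)$, for large $l$. For any curve $\gamma$ mapping to $Y_i$, with pulled back family $\sW_\gamma$, we have
\begin{equation}\label{eq:deligne}
\deg\gamma^*\sN_W=(\xi^{e+1}\cdot\sW_\gamma).
\end{equation}

\begin{prop}\label{prop:height}
\begin{enumerate}
\item For a line bundle $A$ on a model of $V$, the number $[A]_\omega$ is the same for all small generic families $\omega$. We denote it by $[A]$.
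\item If $\omega'$ is a generic family on $W$ lying over a small family on $V$, then $[\sN_W]\leq(e+1)\delta\,[\xi]_{\omega'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be the pullback of $\sO(1)$ by the function $(t^{h_i})_i\in F$. On $\widetilde V_i$ it is the class of $h_i$ fibers of $t$, so $[H]_\omega=1$. Let $L_m$ be $d^{-m}$ times the pullback of $\sO_{\P^r}(1)$ by $\tilde f^m$, on a model of $V$ where this map is a morphism. The $L_m$ are nef and have three further properties.
\begin{itemize}
\item[(a)] $\langle L_m^NH\rangle=\delta_0$, where $\delta_0>0$ does not depend on $m$.
\item[(b)] $[L_m]_\omega\to0$ for every small generic family $\omega$.
\item[(c)] There is $c_1$ such that $L_0+c_1H-L_m$ is $\Q$-effective on the normalization of $\widetilde V_i$, for each $m$ and almost all $i$.
\end{itemize}
Properties (a) and (b) follow from the definitions. For (c), write $\tilde f_i$ with coefficients in $k_i[t]$ of degree at most $c_1h_i$. Then $\tilde f_i^m$ is given by forms of degree $d^m$ whose coefficients have degree at most $c_1d^mh_i$. By (c), the product of a power of $L_m$ with fixed nef classes is bounded independently of $m$.

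Twisting $\sE$ by a line bundle changes both sides of (2) by the same amount, so we may assume that $\xi$ is nef. We claim that, for a $\Q$-line bundle $A$ on a model of $V$,
\begin{equation}\label{eq:claim}
\limsup_{m\to\infty}\big\langle L_m^N\,(\sN_W+(e+1)\delta A)\big\rangle>0\quad\Longrightarrow\quad[\xi+A]_{\omega'}\geq0.
\end{equation}
Write $A=A_2-A_1$ with $A_1,A_2$ nef. Put $n=N+e+1$ and $\Lambda=bL_m+\xi+A_2$ with $b\geq1$. On $W$, a product of more than $N+1$ classes coming from $V$ vanishes. A product of $N+1$ such classes with $\xi^e$ is $\delta$ times their product on $V$. By \eqref{eq:deligne}, a product of $N$ such classes with $\xi^{e+1}$ is their product with $\sN_W$ on $V$. Expanding, and discarding non-negative terms in the first line, we find
\begin{align*}
\langle\Lambda^n\rangle&\geq\tbinom nNb^N\big\langle L_m^N(\sN_W+(e+1)\delta A_2)\big\rangle,\\
n\langle\Lambda^{n-1}A_1\rangle&\leq\tbinom nNb^N(e+1)\delta\,\langle L_m^NA_1\rangle+Cb^{N-1},
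\end{align*}
where $C$ is independent of $b$ and $m$ by (c). Under the hypothesis of \eqref{eq:claim} we can therefore fix $b$ so that Lemma \ref{lem:siu} applies for infinitely many $m$. It gives $[bL_m+\xi+A]_{\omega'}\geq0$, and (b) proves the claim.

Take $W=V$ and $\sE=\sO$, so that $\xi$ and $\sN_W$ are trivial. Applying \eqref{eq:claim} to $\pm A-sH$ with $s\in\Q$ gives $[A]_\omega=\lim_m\langle L_m^NA\rangle/\delta_0$. This proves (1). For (2), apply \eqref{eq:claim} to $A=sH-\sN_W/((e+1)\delta)$ with $s>0$, and let $s\to0$.
\end{proof}

\subsection{Splittings of negative extensions}

\begin{prop}\label{prop:split}
Let $S\subset V(F)$ be small and Zariski dense. Let $\sE$ be a vector bundle on a model of $V$, with a homomorphism $\sigma:\sE\to\sO$. Assume the following.
\begin{enumerate}
\item For each $y\in S$ and almost all $i$, we are given a global section $w_{y,i}$ of $\gamma_{y,i}^*\sE$ with $\sigma(w_{y,i})=1$.
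\item There are a generic family $\omega$ on $S$ and $c>0$ such that, for almost all $(y,i)$, every line subbundle of $\ker(\gamma_{y,i}^*\sigma)$ has degree at most $-ch_i$.
\end{enumerate}
Then there is a subvariety $W$ of the projective bundle, dominating $V$ and with $F(W)/F(V)$ finite and purely inseparable, which contains the point $[w_y]$ for all $y\in S$ outside a proper closed subset of $V$.
\end{prop}

\begin{proof}
The class $\xi$ has degree $0$ on the sections $[w_{y,i}]$. So the $[w_y]$ form a bounded set of $F$-points. Let $W$ be any irreducible component of its closure which dominates $V$. It has a dense set of rational points, so it is geometrically integral, and it carries a generic family $\omega'$ with $[\xi]_{\omega'}=0$. By Proposition \ref{prop:height}, $[\sN_W]_\omega\leq0$. By \eqref{eq:deligne}, for almost all $(y,i)$ in the family $\omega$ and $\gamma=\gamma_{y,i}$,
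\begin{equation}\label{eq:smallfiber}
(\xi^{e+1}\cdot\sW_\gamma)<ch_i.
\end{equation}

We have $\gamma^*\sE=\sO\cdot w_{y,i}\oplus\bigoplus_l\sO(a_l)$ with all $a_l\leq-ch_i$. In particular $\xi$ is nef on $\P(\gamma^*\sE)$. Every irreducible component $\Sigma$ of $\sW_\gamma$ has dimension $e+1$ and dominates $\P^1$. Suppose that $\Sigma$ is not the section $[w_{y,i}]$. Then for some $l$ the projection to $\sO(a_l)$ does not vanish on $\Sigma$. This projection is a section of $\xi+a_l\mathfrak f$, where $\mathfrak f$ is the class of a fiber. Hence
$$(\xi^{e+1}\cdot\Sigma)\geq-a_l\,(\xi^e\cdot\mathfrak f\cdot\Sigma)\geq ch_i,$$
contradicting \eqref{eq:smallfiber}.

So for $\omega$-almost all $y$, the fiber of $W$ over $y$ has $[w_y]$ as its only geometric point. These $y$ are Zariski dense, so $W$ is purely inseparable over $V$. The corresponding points $[w_y]$ are dense in $W$, so $W$ is determined by $\omega$. It is thus the only component that dominates $V$.
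\end{proof}

\section{Hasse derivatives of small points}\label{sec:hasse}

\subsection{Statement}\label{ss:statement}
Let $K_i/k_i(t)$ be separable extensions of a fixed degree $D$. Let $f_i\in K_i(z)$ have degree $d$, and let $h_i:=\hgt(f_i)\geq1$, with heights normalized relative to $K_i$. We use the notation of Section \ref{ss:models} for these $h_i$. Let $K\subset\prod_\sU K_i$ be the field of elements of height $O(h)$, and let $f\in K(z)$ be the map defined by the $f_i$. Let $x_0\in K$ and $x_n:=f^n(x_0)$ for integers $n\geq0$. We assume:
\begin{itemize}
\item[(H1)] $K_i=k_i(t,\theta_i)$ with $\hgt(\theta_i)=O(h)$, and $K_i$ has genus $O(h)$;
\item[(H2)] $0,1,\infty$ are preperiodic for $f$;
\item[(H3)] the points $x_n$ are distinct, and $\hh(x_0)=o(h)$.
\end{itemize}
Then $K=F(\theta)$ is separable of degree $D$ over $F$. By \eqref{eq:global}, each $x_n$ has height at most $4h_i$ for almost all $i$.

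Let $\tau:K_i\to K_i[[T]]$ be the unique $k_i$-algebra homomorphism with $\tau(t)=t+T$ and $\tau(a)\equiv a\bmod T$. The \emph{Hasse derivatives} are defined by $\tau(a)=\sum_j\partial_j(a)T^j$, and $\partial:=\partial_1=d/dt$. For $a\in k_i(t)$ and every place $v$ of $k_i(t)$, including $\infty$,
\begin{equation}\label{eq:integral}
|\partial_ja|_v\leq\max\{1,|a|_v\}^{j+1}.
\end{equation}
So $\tau$ induces a homomorphism $F\to F[[T]]$, and by Hensel's lemma also $K\to K[[T]]$. For $R\in K(z)$ we write $R^\tau=R+R^\partial T+\cdots$ for the result of applying $\tau$ to the coefficients. If $R^\partial=0$, then $\partial$ kills the ratios of the coefficients of $R$, written in lowest terms.

\begin{thm}\label{thm:derivative}
Under {\rm(H1)--(H3)}, we have $f^\partial=0$, and $\partial x_n=0$ for infinitely many $n$.
\end{thm}

\subsection{The jets are algebraic}
Let $X$ be the Weil restriction of $\P^1$ from $K$ to $F$, and let $\tilde f$ be the endomorphism induced by $f$. Over a separable closure of $F$ we have $X\cong(\P^1)^D$. The norm of $\sO(1)$ gives a form of the Segre embedding, in which $\tilde f$ is given by forms of degree $d$. The variety $X$ contains $\A^D$, where $y=(y^{(0)},\dots,y^{(D-1)})$ corresponds to $x=\sum_ay^{(a)}\theta^a$. Let $y_n\in\A^D(F)$ correspond to $x_n$. The set of all $y_n$ is bounded and forward invariant, hence small.

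The closures of the sets $\{y_n:n\geq n_0\}$ stabilize as $n_0$ grows. The limit is a union of varieties of positive dimension which are permuted by $\tilde f$. Choose a generic family of orbit points on one of them. By Lemma \ref{lem:interp}, either this family or its image under $\tilde f$ satisfies $\hgt(x)\geq c_0h$ almost everywhere. We thus obtain a variety $Z\subset X$ of dimension $N\geq1$ and an integer $\mu\geq 1$ with $\tilde f^\mu(Z)=Z$, such that the set $S$ of orbit points in $Z$ carries a generic family $\omega$ with $\hgt(x)\geq c_0h$ almost everywhere.

\begin{prop}\label{prop:jets}
For each $j\geq0$ there is a variety $V_j\subset\A^{D(j+1)}$ over $F$, dominating $Z$ and with $F(V_j)/F(Z)$ finite and purely inseparable, which contains $(y,\partial_1y,\dots,\partial_jy)$ for all $y\in S$ outside a proper closed subset of $Z$.
\end{prop}

\begin{proof}
Fix $m$ and $\nu$ with $2d/\nu+3\varepsilon_m\leq c_0/2$. By (H1), the sets given by Lemma \ref{lem:lattice} for the maps $f_i$ define a finite set $\Psi\subset K\times\PGL_2(K)$. We regard each pair $(\beta,\varphi)\in\Psi$ as the rational function $\psi(y)=\Tr(\beta\varphi(x))$ on $\A^D_F$. It is defined at all but finitely many $y_n$. Identifying $F^D$ with $K$, its differential is $d\psi(u)=\Tr(\beta\varphi'(x)u)$.

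Take $V_0=Z\cap\A^D$, and suppose that $V=V_{j-1}$ has been constructed. By \eqref{eq:integral} the $(j-1)$-jets of the points of $S$ form a bounded set. Those lying on $V$ form a small dense subset, and $\omega$ lifts to a generic family on it. The chain rule gives
$$\partial_j(\psi(y))=d\psi(\partial_jy)+\psi_j(y,\partial_1y,\dots,\partial_{j-1}y)$$
with $\psi_j\in F(V)$. Consider the linear map over $F(V)$
$$(s,u)\longmapsto\Big(s,\ \big(d\psi(u)+s\,\psi_j\big)_{\psi\in\Psi}\Big).$$
It is injective by the first assertion of Lemma \ref{lem:lattice}. Choose a model of $V$ on which every $\psi$ is a morphism to $\P^1$, and on which the image of this map extends to a subbundle
$$\sE\subset\sO\oplus\bigoplus_{\psi\in\Psi}\sO\big((j+1)\psi^*(\infty)\big).$$
Let $\sigma:\sE\to\sO$ be the first projection. We discard the points lying in the proper closed subset where these constructions do not specialize, and check the hypotheses of Proposition \ref{prop:split}.

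The vector $(1,\partial_jy)$ is sent to $(1,(\partial_j(\psi(y)))_\psi)$. By \eqref{eq:integral} this is a global section $w_{y,i}$ of $\gamma_{y,i}^*\sE$, which gives (1).

For (2), take a line subbundle of the kernel of $\sigma$, and a rational section $(0,u)$ of it with divisor $\mathfrak a$. At a place $v$ where $\psi(y)$ is integral we have $\ord_vd\psi(u)\geq a_v$. So Lemma \ref{lem:lattice} applies. By (H2), (H3) and Lemma \ref{lem:excess}, all but finitely many $x_n$ satisfy $e_m(x_n,a)\leq\varepsilon_mh$ for $a=0,1,\infty$. Hence, for almost all $(y,i)$,
$$D\deg\mathfrak a\leq-c_0h_i+(2d/\nu+3\varepsilon_m)h_i\leq-c_0h_i/2.$$

Proposition \ref{prop:split} now gives a variety $W$. In the chart $s\neq0$, with coordinates $u/s$, its closure is the required $V_j$.
\end{proof}

\subsection{The jets have no poles}
Let $\Omega$ be an algebraic closure of $K$. Let $J_j$ be the variety of $j$-jets of $\P^1$ over $\Omega$, so that $J_j(\Omega)=\P^1(\Omega[T]/T^{j+1})$. The projection $J_j\to J_{j-1}$ is a torsor under the pullback of the tangent bundle of $\P^1$. The map $f^\tau$ has invertible resultant, so it induces morphisms $f_j:J_j\to J_j$. They are affine linear on the fibers over $J_{j-1}$, and they send $\tau(x)$ to $\tau(f(x))$ for $x\in\P^1(K)$.

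\begin{prop}\label{prop:curves}
There are irreducible curves $\Gamma_j\subset J_j$, finite over $\P^1$, such that:
\begin{enumerate}
\item $\Gamma_j$ maps onto $\Gamma_{j-1}$, and $f_j^\mu(\Gamma_j)\subset\Gamma_j$;
\item $\Gamma_j$ contains the $j$-jet $\tau(x_n)$ for infinitely many $n$;
\item for each $a\in\P^1(\Omega)$, the number of points of $\Gamma_j$ over $a$ is bounded independently of $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline V_j$ be the normalization of $Z_\Omega$ in $\Omega(V_j)$, and let $L$ be the pullback to $\overline V_j$ of the hyperplane class of $X$. It is ample. By Proposition \ref{prop:jets}, the maps $\overline V_j\to\overline V_0$ are finite homeomorphisms.

The $j$-jet of $\tilde f^\mu(y)$ is a rational function of the $j$-jet of $y$. The jets of points of $S$ are dense in $V_j$, and $\tilde f^\mu(S)\subset S$, so this rational map preserves $V_j$. Hence $\tilde f^\mu$ lifts to a finite endomorphism $G$ of $\overline V_j$, with $G^*L=d^\mu L$. The formula $\tau(x)=\sum_a\tau(y^{(a)})\tau(\theta)^a$ defines a rational map $\rho_j:\overline V_j\dashrightarrow J_j$ with
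\begin{equation}\label{eq:equivariant}
\rho_j\circ G=f_j^\mu\circ\rho_j.
\end{equation}

We show by induction that $\rho_j$ is a morphism. The map $\rho_0$ is a morphism, since it comes from a projection $(\P^1)^D\to\P^1$. It is non-constant because the $x_n$ are distinct. If $\rho_{j-1}$ is a morphism, then $\rho_j$ is a rational section of a torsor under a line bundle on $\overline V_j$. Let $\Pi$ be its divisor of poles. Since $f_j^\mu$ is a morphism and is affine linear on fibers, \eqref{eq:equivariant} gives $G^*\Pi\leq\Pi$. But the projection formula gives $(G^*\Pi\cdot L^{N-1})=d^\mu(\Pi\cdot L^{N-1})$. So $\Pi=0$, and $\rho_j$ is a morphism by normality.

Put $\Gamma_j:=\rho_j(\overline V_j)$. It is complete and $J_j$ is affine over $\P^1$, so it is a curve, finite over $\P^1$. Properties (1) and (2) are clear. Each connected component of the fiber of $\overline V_j\to\P^1$ over $a$ is sent to a single point of $\Gamma_j$. The number of these components does not depend on $j$, which gives (3).
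\end{proof}

\subsection{Proof of Theorem \ref{thm:derivative}}
We first observe:
\begin{itemize}
\item[$(*)$] two preperiodic points of $f^\tau$ in $\P^1(\Omega[[T]])$ which agree modulo $T$ are equal.
\end{itemize}
Indeed, both are roots of $P^\tau$, where $P\neq0$ is the binary form over $K$ expressing some relation $f^l=f^{l'}$ with $l<l'$. Since $\tau$ is a field embedding, $P^\tau$ and $P$ have the same number of distinct roots in algebraic closures. Reduction modulo $T$ maps the roots of $P^\tau$ onto the roots of $P$, so it is a bijection between them.

For $a\in\P^1(\Omega)$, let $\Gamma_\infty(a)\subset\P^1(\Omega[[T]])$ be the inverse limit of the fibers of the $\Gamma_j$ over $a$. By Proposition \ref{prop:curves}, this set is finite and non-empty, it maps onto each of those fibers, and $(f^\tau)^\mu$ sends it into $\Gamma_\infty(f^\mu(a))$. If $a$ is preperiodic, every point of $\Gamma_\infty(a)$ is therefore preperiodic for $f^\tau$. By $(*)$ it consists of one point $w(a)$, and
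\begin{equation}\label{eq:w}
f^\tau(w(a))=w(f(a)).
\end{equation}
The constant points $0,1,\infty$ are preperiodic for $f^\tau$ by (H2). So $w(a)=a$ for these three points.

The map $f$ has infinitely many preperiodic points \cite[Theorem 5.1]{Fa}, and $\Gamma_1$ has a single point over each. So $\Gamma_1\to\P^1$ is purely inseparable. Consequently there is a relation
$$(\partial x_n)^q=R(x_n),$$
valid for infinitely many $n$ with $\tau(x_n)\in\Gamma_1$, where $q$ is $1$ or a power of the characteristic $p$ of $K$. By interpolation $R\in K(z)$. Choose such a relation with $q$ minimal.

Suppose that $q>1$. Differentiating gives $R^\partial(x_n)+R'(x_n)\partial x_n=0$. If $R'\neq0$, this is a relation with $q=1$. If $R'=0$, then also $R^\partial=0$. Since the kernel of $\partial$ on $K$ is $K^p$, the function $R$ is then a $p$-th power in $K(z)$. Both cases contradict minimality, so $q=1$.

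Thus $\Gamma_1$ is finite and birational over $\P^1$. It is a section of $J_1$, that is, a regular vector field on $\P^1$. It vanishes at $0$, $1$ and $\infty$, so it is zero. By Proposition \ref{prop:curves}(2), $\partial x_n=0$ for infinitely many $n$. Moreover $w(a)\equiv a\bmod T^2$ for every preperiodic $a$. By \eqref{eq:w}, $f^\partial$ vanishes at infinitely many points, so $f^\partial=0$. \qed

\section{Gonality of small curves: proof of Theorem \ref{thm:main}}\label{sec:main}

It suffices to find $c$ and $C'$ such that every point of the set in Theorem \ref{thm:main} has an orbit of at most $C'$ elements. Such a point solves one of the equations $f^l(z)=f^{l'}(z)$ with $l<l'\leq C'$, and each of these has at most $d^l+d^{l'}$ solutions.

Suppose that there are no such constants. For each $i$ we then have a function field $K_i$ over an algebraically closed field $k_i$, a non-isotrivial $f_i\in K_i(z)$ of degree $d$, and a point of gonality at most $D$, with canonical height at most $h(f_i)/i$ and with at least $i$ points in its orbit. A change of ground field multiplies both heights by the same factor. So we may assume that the point is $K_i$-rational and that $\gonal(K_i)\leq D$.

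\subsection{Normalization}
The ultraproduct of the $f_i$ has three distinct preperiodic points over a finite extension of $\prod_\sU K_i$. Replace the $K_i$ by the corresponding extensions, which have bounded degree, increase $D$, and conjugate. We may then assume that $0,1,\infty$ are preperiodic for $f_i$ with orbits of bounded size.

From now on we omit the index $i$. Each assertion involving finitely many iterates is meant for almost all $i$. We write $x_0,x_1,\dots$ for the orbit and $h=\hgt(f)$. Then $h\geq h(f)$, and $h\geq1$ since $f$ is non-isotrivial. So (H2) and (H3) hold. Choose a non-constant $t\in K$ of least degree. It is not a $p$-th power if the characteristic is $p>0$, so $K/k(t)$ is separable, of degree at most $D$.

Let $k(f)\neq k$ be the field generated by the ratios of the coefficients of $f$. In characteristic $p$, let $q_n$ be the largest power of $p$ such that $k(f,x_n)\subset K^{q_n}$. In characteristic zero put $q_n=1$. Let
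$$K_{(n)}:=k(t^{q_n},f,x_n)\subset K^{q_n}.$$
This field is separable over $k(t^{q_n})$, of some degree $D_n\leq D$. We have $q_n\mid q_{n+1}$ and $K_{(n+1)}\subset K_{(n)}$, so $D_{n+1}\leq D_n$.

For any fixed $n$ we may replace $(K,t,x_0)$ by $(K_{(n)},t^{q_n},x_n)$. This preserves (H2) and (H3). Since $K^{q_n}/K_{(n)}$ is separable, it divides the later $q$'s by $q_n$ and does not change the later fields. Doing this for $n$ large, we may assume that $q_0=1$, that $K=K_{(0)}$, and that $D_n$ does not depend on $n$. Then
\begin{equation}\label{eq:fields}
K_{(n)}=K^{q_n}\qquad\text{for all }n.
\end{equation}

The element $x_0$ is purely inseparable over $K^{q_n}$, of some degree $q'\leq d^n$. So $x_0$ and the coefficients of $f$ lie in $K^{q_n/q'}$. As $q_0=1$, this gives $q_n\leq d^n$. In particular each $q_n$ is independent of $i$, for almost all $i$.

By \eqref{eq:fields}, a general linear combination $\theta_n$ of $x_n$ and the ratios of the coefficients of $f$ generates $K^{q_n}$ over $k(t^{q_n})$. Its height relative to $K^{q_n}$ is at most $8(d+1)h/q_n$. The fields $K^{q_n}$ and $K$ have the same genus $g$. Riemann's inequality \cite[Corollary 3.11.4]{St} therefore gives
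\begin{equation}\label{eq:genus}
g\leq8(d+1)D\,h/q_n\qquad\text{for all }n.
\end{equation}
The case $n=0$ shows that (H1) holds.

\subsection{The case where \texorpdfstring{$q_n$}{qn} is bounded}
After one more replacement, $q_n=1$ for all $n$. By Theorem \ref{thm:derivative} there is an $n$ such that $\partial$ vanishes on $k(f,x_n)$. In characteristic zero this contradicts $k(f)\neq k$. In characteristic $p$ it gives $k(f,x_n)\subset K^p$, which contradicts $q_n=1$.

\subsection{The case where \texorpdfstring{$q_n$}{qn} is unbounded}
Now the characteristic is a fixed prime $p$. Since $k(f)\subset K^{q_n}$, every $r_w$ is divisible by $q_n$. So the number $s$ of bad places is at most $2dh/q_n$, for every $n$. Together with \eqref{eq:genus}, this gives
$$2g+s=o(h).$$

Choose $m$ with $3\varepsilon_m\leq c_0/2$. By Lemmas \ref{lem:interp} and \ref{lem:excess}, we can fix $n$ such that
$$\hgt(x_n)\geq c_0h,\qquad e_m(x_n,a)\leq\varepsilon_mh\quad(a=0,1,\infty).$$
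Write $x_n=u^{q_n}$ with $u\in K$. Since $k(f)\subset K^{pq_n}$, the maximality of $q_n$ shows that $u\notin K^p$. The Riemann--Hurwitz formula for the separable map $u:B\to\P^1$ gives
$$\hgt(u)\leq2g-2+\#u^{-1}\{0,1,\infty\}.$$
A good place with $u(w)=a$ contributes at least $q_n$ to $e_m(x_n,a)$. Multiplying by the fixed integer $q_n$, we get
$$c_0h\leq\hgt(x_n)\leq q_n(2g+s)+\sum_{a\in\{0,1,\infty\}}e_m(x_n,a)\leq o(h)+c_0h/2.$$
This contradiction completes the proof of Theorem \ref{thm:main}. \qed

\section{Dynamical uniform boundedness: proof of Theorem \ref{thm:MS} and the corollaries}\label{sec:ubc}

\begin{proof}[Proof of Theorem \ref{thm:MS}]
Let $K$ have degree at most $D$ over $\F_q(t_1,\dots,t_r)$. Since $q+1\geq3$, we may assume that $f$ has three $K$-rational preperiodic points. After conjugating over $K$ they are $0,1,\infty$.

If $f\in\F_q(z)$, every preperiodic point is algebraic over $\F_q$. So $\Preper(f,K)\subset\P^1(\F_q)$.

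Otherwise some ratio $\alpha$ of coefficients of $f$ is transcendental over $\F_q$. Then for some $j$ it is transcendental over $\F_q(t_l:l\neq j)$. Indeed, if not, the coefficients of its minimal polynomial over $\F_q(t_1,\dots,t_r)$ would involve none of the $t_j$. Let $k$ be the algebraic closure of $\F_q(t_l:l\neq j)$ in $\overline K$. The compositum $kK$ is the function field of a curve over $k$, of degree at most $D$ over $k(t_j)$.

We claim that $f$ is non-isotrivial over $k$. Suppose that $\varphi$ conjugates $f$ to a map defined over $k$. Then $\varphi$ sends $0,1,\infty$ to preperiodic points of that map, which lie in $\P^1(k)$. So $\varphi\in\PGL_2(k)$ and $f\in k(z)$, contradicting $\alpha\notin k$. Theorem \ref{thm:main} now gives $\#\Preper(f,K)\leq C(d,D)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gon}]
By Section \ref{sec:main}, for each $D$ there is $C'(d,D)$ such that a dynatomic curve of gonality at most $D$ has an orbit of at most $C'(d,D)$ elements. Let $\gamma_d(n)$ be the least $D$ with $C'(d,D)\geq n$, or $n$ if there is no such $D$.
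\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:preim}]
If $f^n(x)=a$, then $\hh(x)=d^{-n}\hh(a)$. By Theorem \ref{thm:main}, at most $C$ of the preimages in question satisfy $\hh(x)\leq c\,h(f)$. The others have $d^n<\hh(a)/(c\,h(f))$. There are at most $d^n$ of them for each such $n$, so at most $2\hh(a)/(c\,h(f))$ in total.
\end{proof}

\end{document}
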